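# Off-critical Potts maps and forested maps converge to the Brownian sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar maps weighted by the Fortuin–Kasteleyn (Potts) model with real parameter $0<q\le4$. At every ferromagnetic temperature except one explicit value, we prove that the partition function has exponent $-5/2$, that there is a unique giant cluster (primal on one side of this value, dual on the other), and that the map converges as a metric measure space to the Brownian sphere. We prove the same convergence for regular maps carrying a spanning forest with a positive weight per tree. The main tool is a universality theorem: on any regular critical Boltzmann map, a locally defined metric is asymptotically a constant multiple of the graph distance.

## 1. Introduction

Maps are planar and rooted. Random maps of size $n$ *converge to the Brownian sphere* if, for some $c>0$, their vertex sets, with $cn^{-1/4}$ times the graph distance and the uniform probability measure, converge to it in law in the Gromov–Hausdorff–Prokhorov (GHP) sense. Limits are taken along the sizes that occur. "Whp" means with probability tending to 1, and $c,C$ are positive constants that may change from line to line.

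### Previous work

Bernardi and Bousquet-Mélou [BB1, BB2] proved that the Potts generating function of planar maps is differentially algebraic. Bousquet-Mélou and Courtiel [BC] pointed out that these equations had yielded neither the asymptotics nor the phase transitions. They treated the limit $q\to0$, that is, $p$-valent maps with a spanning forest and a weight $u$ per tree. For $p=3,4$ and $u>0$ they found the exponent $-5/2$ of undecorated maps.

Asymptotics are also known in special algebraic cases, notably $q=2$ [BB1, AMS] and $q=3$ on triangulations [BN]. For general $q$, functional equations were obtained in [GJSZ, BBG2], and [BBG2] derives the expected critical surface from them. Berestycki and Da Silva [BD] recently proved that the self-dual point is critical, with exact cluster exponents at that point and exponential decay estimates away from it.

Convergence to the Brownian sphere is known for quadrangulations [LG3, Mi2], for regular critical Boltzmann maps [LG3, Ma, AA], and for various constrained families, most recently non-separable maps [St]. Local modifications of the distance have been treated for particular uniform families with a skeleton decomposition, starting with triangulations [CL] and quadrangulations [Le]. Non-critical statistical mechanics models are expected to have the same limit. To my knowledge this was open for Potts-weighted maps with $q\neq1$, including the Ising model, and for forested maps.

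### Results

An *FK map* is a map with a set $\omega$ of open edges. Let $\omega^*$ be the set of duals of the closed edges. Let $k(\omega)$ and $k(\omega^*)$ count the primal and dual clusters, isolated vertices included. For $a,b,v>0$, give the FK map the weight
$$a^{k(\omega)}\,b^{k(\omega^*)}\,v^{|\omega|}.$$
Let $Z_n$ be the total weight of FK maps with $n$ edges, and put $q=ab$. The $q$-state Potts model with weight $1+v$ per monochromatic edge is the case $(a,b)=(q,1)$. The Tutte polynomial $T_M(x,y)$ is the case $(a,b,v)=(x-1,y-1,1)$.

For $q\le4$, write $\sqrt q=2\cos\pi\theta$ with $0\le\theta<1/2$. Put $\mathrm s(\phi)=\sin(\theta\phi)/\theta$, with $\mathrm s(\phi)=\phi$ if $\theta=0$. Define $\phi_0\in(0,\pi)$ and $v_c=v_c(a,b)$ by
$$\frac{\int_0^{\phi_0}\mathrm s(\phi)\sin\phi\,d\phi}{\int_0^{\pi-\phi_0}\mathrm s(\phi)\sin\phi\,d\phi}=\sqrt{\frac ab},\qquad v_c=\sqrt{\frac ab}\;\frac{\mathrm s(\phi_0)}{\mathrm s(\pi-\phi_0)}.\tag{1}$$
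The first ratio increases from $0$ to $\infty$, so $\phi_0$ is unique.

**Theorem 1.** *Let $a,b,v>0$ with $ab\le4$ and $v\ne v_c(a,b)$.*

1. *We have $Z_n\sim C\,t_c^{-n}n^{-5/2}$, where $t_c$ is real-analytic in $v$ on each side of $v_c$.*
2. *If $v>v_c$, then whp the random FK map with $n$ edges has one primal cluster with $(c+o(1))n$ edges, its other primal clusters have at most $n^{3/4}$ edges, and its dual clusters have $O(\log n)$ edges. If $v<v_c$, the same holds with primal and dual exchanged.*
3. *The underlying map converges to the Brownian sphere.*

We have $v_c=1$ exactly when $a=b$. So the theorem covers maps weighted by $T_M(x,y)$ whenever $x,y>1$, $x\neq y$ and $(x-1)(y-1)\le4$. For the Ising model, (1) gives $\cos\phi_0=-1/9$ and $1+v_c=(3+\sqrt5)/2$, the value found in [BB1].

**Theorem 2.** *Let $p\ge3$ and $u>0$. Random $p$-valent maps with $n$ faces and a spanning forest, weighted by $u$ per tree, converge to the Brownian sphere. So do uniform $p$-valent maps.*

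Both results rest on Theorem 3 below. I do not treat $v=v_c$, $q>4$ or $u\le0$.

## 2. Boltzmann maps and local metrics

Let $g=(g_k)_{k\ge1}$ be nonnegative, with $g_k>0$ for some $k\ge3$. A map has weight $\mathrm w(M)=\prod_fg_{\deg f}$. Let $W_l$ be the total weight of maps whose root face has degree $l$ and is not weighted, with $W_0=1$. Put $U(x)=\sum g_kx^{k-1}$.

The sequence $g$ is *admissible* if pointed maps have finite total weight. Equivalently, the system
$$R=1+[\zeta^1]\,U(R\zeta+S+\zeta^{-1}),\qquad S=[\zeta^0]\,U(R\zeta+S+\zeta^{-1})\tag{2}$$
has a finite nonnegative solution. Let $(R,S)$ be the least one. Put $\Gamma=S+2\sqrt R$ and $x(\phi)=S+2\sqrt R\cos\phi$, and call $x([0,\pi])$ the *cut*.

Let $\mathbb P$ be the law proportional to $\mathrm w$, and let $V,E$ be the numbers of vertices and edges. Put $\mathbb P_n=\mathbb P(\cdot\mid V=n)$. We use four known facts.

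**(B1)** [Mi1, Bu] The Jacobian $J$ of the right side of (2) has $J_{11}=J_{22}$ and eigenvalues $\lambda_\pm=J_{11}\pm\sqrt R\,J_{21}$, with $\lambda_+\le1$. One calls $g$ *critical* if $\lambda_+=1$, and *regular* if $U$ has radius of convergence larger than $\Gamma$.

**(B2)** (One-cut lemma [BBG1].) We have $W_l=\int x^l\rho(x)\,dx$, where $\rho$ is the probability density, positive inside the cut, given by
$$\rho(x)=\frac{\sqrt{4R-(x-S)^2}}{2\pi}\Big(1-\int_0^\pi\frac{U(x)-U(x(\phi))}{x-x(\phi)}\frac{d\phi}\pi\Big).$$
The bracket equals $1-\lambda_+$ at $x=\Gamma$. The Stieltjes transform $G$ of $\rho$ is bounded. Its boundary values on the cut are continuous and satisfy $G^++G^-=x-U(x)$.

**(B3)** (Cylinder formula [Ey, Ch. 3].) With $p_{kj}=\int_0^\pi x(\phi)^k\cos(j\phi)\,d\phi/\pi$,
$$k\,\partial W_l/\partial g_k=\sum_{j\ge1}j\,p_{kj}\,p_{lj}.$$
This is a polynomial in $R,S$ with nonnegative coefficients.

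**(B4)** [LG3, Ma, AA] If $g$ is regular critical, maps with law $\mathbb P_n$ converge to the Brownian sphere.

### Local metrics

Fix one of two conventions. Either the *ports* of a face are its corners and the ports of the map are its vertices, or the ports of a face are its sides and the ports of the map are its edges.

Given the map, decorate its faces independently. A face $f$ of degree $k$ receives a triple $(\delta_f,w_f,\mathsf m_f)$ whose law depends only on $k$ and is invariant under rotation. Here $w_f\ge k$, $\mathsf m_f\ge0$ is a mass, and $\delta_f$ is a metric on the $k$ ports of $f$ with nonzero values in $[1,w_f]$. We assume
$$\sum_kg_k\Gamma^k\,\mathbb E_k[e^{sw}]<\infty\ \text{ for some }s>0,\qquad \mathbb E_k[\mathsf m]\le C_\varepsilon e^{\varepsilon k}\ \text{ for all }\varepsilon>0.\tag{3}$$

Let $d'$ be the shortest-path metric on the ports of the map, where a step inside $f$ costs $\delta_f$. Let $d$ be the graph distance. To compare them, we represent an edge or a face by any of its vertices.

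**Theorem 3.** *Let $g$ be regular critical and assume (3). There is a constant $\mathsf c\in(0,\infty)$ such that, in probability under $\mathbb P_n$,*
$$n^{-1/4}\max_{p,p'}\big|d'(p,p')-\mathsf c\,d(p,p')\big|\to0.$$
*Moreover, the measure giving mass $\mathsf m_f/n$ to each face $f$ is at Prokhorov distance $o(1)$, for $n^{-1/4}d$ and in probability, from a constant multiple of the uniform measure on vertices.*

Section 3 shows that $d$ and $d'$ are comparable. Section 4 constructs $\mathsf c$ as a time constant in the map cut open along a geodesic. Section 5 removes the cut, using the geometry of the Brownian sphere. The use of subadditivity is inspired by [CL], and the comparison of bi-Lipschitz subsequential limits by [GM].

## 3. A priori estimates

### 3.1. A lattice-animal bound

Call a set of vertices *linked* if it is connected for the relation "lie on a common face". For $\Lambda\ge1$, let $\mathcal A_\Lambda$ be the event that every linked set $X$ satisfies
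$$\sum_{f\text{ incident to }X}w_f\le K(|X|+\Lambda).\tag{4}$$

**Lemma 4.** *Let $g$ be admissible and assume (3). For $K$ large enough, the $\mathbb P$-probability that (4) fails for some linked set containing the root vertex is at most $e^{-\Lambda}$. Consequently*
$$\mathbb P(\mathcal A_\Lambda^c,\ E\le N)\le2Ne^{-\Lambda},\qquad\mathbb P\big(E>K(V+\Lambda)\big)\le e^{-\Lambda}.$$

*Proof.* We use Budd's peeling process [Bu], started from the root face. Peeling an edge of a hole of perimeter $p$ reveals a new face of degree $k$ with probability $g_kW_{p+k-2}/W_p$. Otherwise the edge is glued to another edge of the hole. It is glued to a specified neighbouring edge with probability $W_{p-2}/W_p$.

By (B2), $W_p\asymp\int|x|^p\rho$ for the perimeters that occur. Hence $W_{p+k-2}\le C\Gamma^kW_p$ and $W_{p-2}\ge cW_p$. By (3), the weight $w_f$ revealed in one step has an exponential tail, uniformly in the past.

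To *close* a vertex, peel the edge on its left until the vertex is no longer on a hole. Any two consecutive steps achieve this with probability at least $c$; the second step is needed only if $p=1$. So the weight revealed while closing a vertex also has a uniform exponential tail.

Number the corners in order of discovery. A sequence $i_1<\dots<i_k$ defines a strategy: at stage $j$, close the vertex at corner $i_j$, if that corner has been discovered. The total weight $T$ revealed by a fixed strategy satisfies $\mathbb Ee^{sT}\le C^{k+1}$ for some $s>0$.

Let $X$ be linked, of size $k$, and contain the root vertex. At each stage, take the least index of a discovered corner at a vertex of $X$ not yet treated. Such a corner exists because $X$ is linked, and these indices increase. This strategy reveals all faces incident to $X$, and $i_k\le T$. So the probability that the sum in (4) exceeds $y$ for some such $X$ is at most
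$$\sum_{j\ge y-1}\binom jkC^{k+1}e^{-sj}\le C_1^{\,k}e^{-sy/2},$$
where we used $\binom jk\le(4/s)^ke^{sj/4}$. Take $y=K(k+\Lambda)$ and sum over $k$. The two consequences follow by re-rooting, and by taking for $X$ the set of all vertices. ∎

On $\mathcal A_\Lambda$ we have
$$d\le K(d'+1+\Lambda).\tag{5}$$
Indeed, the ports along a $d'$-geodesic give a linked set of size at most $d'+1$, and one can walk along the boundaries of the faces that the geodesic uses. Conversely, if two ports are joined by a walk with $k$ vertices, then
$$d'\le K(k+\Lambda),\tag{6}$$
by passing through the faces incident to the walk. The bound (6) also holds for the internal $d'$-distance of any of the slices below, provided the walk lies in the slice. The reason is that a slice with an inner face is bounded by a simple cycle, so its inner faces around any vertex are connected through inner edges.

### 3.2. Slices

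We recall the slice decomposition of Bouttier and Guitter [BG]. A *slice* is a map whose boundary consists of a base edge $AB$, a *left side* which is a geodesic from $A$ to an apex $O$, and a *right side* which is the unique geodesic from $B$ to $O$. The two sides meet only at $O$.

It is an R-slice if $d(A,O)=d(B,O)+1$, and an S-slice if $d(A,O)=d(B,O)$. The total weights of these two kinds are $R$ and $S$. The single edge with $O=B$ is the *empty* R-slice.

In a slice with an inner face, the other edges of the face adjacent to the base form a path from $A$ to $B$. Cut along the leftmost geodesics from the vertices of this path to $O$. This gives an R-slice for each step that gets closer to $O$, and an S-slice for each step at constant distance. The decomposition is bijective, respects distances to the apex, and yields (2).

Let $\mathbb Q$ be the Boltzmann law on decorated R-slices. Iterate the decomposition, and call the R-slices that appear *nodes*. They form a plane Galton–Watson tree whose leaves are the empty slices. We write $\mathcal S_u$ for the slice at node $u$. The *block* of $u$ consists of the faces of $\mathcal S_u$ that lie in no child slice. Its size is the sum of their degrees.

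The mean number of children is $J_{11}+J_{12}J_{21}/(1-J_{22})$. It equals 1 if $g$ is critical, and is less than 1 otherwise. If $g$ is regular, block sizes have exponential tails, because $J_{22}<1$.

Let $H=d(A,O)$, and give each vertex the *level* $d(\cdot,O)-H$. The level $\ell(u)$ of a node is that of the first vertex of its base. Let $L$ be the number of leaves. By induction on the decomposition, each vertex not on the right side is the first vertex of exactly one leaf, and:

**(P)** The edge of the left side from level $j$ to level $j-1$ is the first leaf of level $j$ in depth-first order.

Reversing the order of the steps in all the paths preserves weights and changes the sign of every $\ell(u)$. So the mean measure of the levels of the children of the root is symmetric.

Finally, glue the left side to the base and the right side. This is a bijection from nonempty R-slices to maps with a marked vertex $y$ whose root edge points towards $y$, and it gives $V=L+1$. By re-rooting invariance,
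$$\mathbb E_{\mathbb Q}[F;\text{nonempty}]=C_0\,\mathbb E_{\mathbb P}\Big[\frac1{2E}\sum_{(e,y)}F(M,e,y)\Big].\tag{7}$$
The sum is over oriented edges $e$ pointing towards $y$, and it has between $V(V-1)$ and $EV$ terms. With Lemma 4, this transfers estimates between $\mathbb P$ and $\mathbb Q$. For example, if $g$ is regular and not critical, then $E$ has an exponential tail under $\mathbb P$. Put $\mathbb Q_n=\mathbb Q(\cdot\mid L=n-1)$.

**Lemma 5.** *Let $g$ be regular critical, and let $N_k$ be the number of faces of degree $k$.*

(a) *$\mathbb Q(L=n)\sim cn^{-3/2}$ and $\mathbb P(V=n)\asymp n^{-5/2}$.*

(b) *$\mathbb Q(H>r)\asymp r^{-2}$, and $n^{1/4}/H$ is tight under $\mathbb Q_n$.*

(c) *There are exponentially decaying constants $\nu_k$ such that $\sup_k|N_k-\nu_kn|\le n^{0.6}$ with $\mathbb P_n$-probability at least $1-Ce^{-n^c}$.*

(d) *$\mathbb P(E\le n^{3/4},\ \mathrm{diam}>n^{1/5})\le Ce^{-n^c}$.*

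*Proof.* (a) The first estimate is standard for critical Galton–Watson trees [Ko]. The second follows from (7) and Lemma 4.

(b) By (7) and (a), $\mathbb Q_n$ is at most a constant times the law of $\mathbb P_n$ with a uniform marked vertex. Tightness follows from (B4), and with (a) it gives the lower bound.

For the upper bound, let $\ell_i$ be the levels of the children of the root. The function $\psi(r)=\mathbb Q(H>r)$ is the least solution of
$$\psi(r)=1-\mathbb E\prod_i\big(1-\psi(r+\ell_i)\big)\quad(r\ge1),\qquad\psi(r)=1\quad(r\le0).$$
Let $\bar\psi(r)=\min(1,A^2/r_+^2)$. For $r>A$ with $A$ large, symmetry and Taylor's formula give
$$\mathbb E\sum_i\bar\psi(r+\ell_i)\le\bar\psi(r)+CA^2r^{-4}.$$
When there are at least two children, $1-\prod(1-x_i)\le\sum x_i-x_1x_2$. The subtracted term has expectation at least $cA^4r^{-4}$. So $\bar\psi$ is a supersolution for large $A$, and $\psi\le\bar\psi$.

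(c) In depth-first order, the blocks form an initial segment of an i.i.d. sequence with exponential tails. Apply moderate deviation bounds to this sequence. The conditioning and the transfer (7) cost only powers of $n$.

(d) By (7), it suffices to bound $\mathbb Q(L\le 2n^{3/4},H>n^{1/5})$. We use the many-to-one formula: a sum over nodes of height $h$ equals an expectation for a spine of $h$ i.i.d. size-biased blocks, with independent $\mathbb Q$-trees at the other children.

Take $h=\lceil n^{0.38}\rceil$. Each step of the spine carries more than $2n^{3/4}$ leaves with probability at least $cn^{-3/8}$. So the probability that $L\le2n^{3/4}$ and the tree reaches height $h$ is at most $(1-cn^{-3/8})^h$. Levels along the spine form a centred random walk with exponential tails. So a node of height less than $h$ has level below $1-n^{1/5}$ with probability at most $h\exp(-cn^{2/5}/h)$. ∎

## 4. The time constant

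In Sections 4 and 5, $g$ is regular critical. For an R-slice and $0\le j<H$, let $p_j$ be the port of the left side at level $-j$: the vertex, or the edge that descends from it. Let $\tau_j$ be the $d'$-distance from $p_j$ to $p_{H-1}$ inside the slice.

**Proposition 6.** *There is $\mathsf c\in[0,K]$ such that $\mathbb Q(|\tau_0-\mathsf cH|>s)=o(s^{-2})$ as $s\to\infty$.*

*Proof.* Expectations are under $\mathbb Q$. For $r\ge1$ put
$$X_r=\min\{\tau_r,K(H-r)\}\mathbf 1_{H>r},\qquad e_r=\mathbb E(H-r)_+\asymp1/r,\qquad\mathsf c_r=\mathbb EX_r/e_r.$$
Fix a large integer $r$ and an integer $s$ with $r<s\le r^2$. Let $\Lambda=\log^2r$. Let $\mathcal G$ be the event that the glued map has $E\le r^{100}$ and satisfies $\mathcal A_\Lambda$, and that all blocks have size at most $\Lambda$. Then $\mathbb Q(\mathcal G^c)=O(r^{-40})$. Since $H\in L^{3/2}$, we get $\mathbb E[H;\mathcal G^c]=O(r^{-13})$.

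*An exploration.* Visit the nodes in depth-first order, keeping a level $z$ which is initially $-s$. At a node $u$, let $j_u=\ell(u)-z$.

- If $j_u>r$, reveal only the block of $u$.
- If $j_u\le r$, *harvest* $u$: reveal all of $\mathcal S_u$, skip the descendants of $u$, and replace $z$ by $\min(z,\ell(u)-H(\mathcal S_u))$.

The root is not harvested. An unharvested leaf does not descend below $z$. So $z$ is always the minimum of $-s$ and the lowest level reached by the leaves seen so far. Its total decrease is $(H-s)_+$.

The decision to harvest depends only on the past. Hence the harvested slices are the first $N$ terms of an i.i.d. sequence $(\mathcal S^i)$ with law $\mathbb Q$, and $\{N\ge i\}$ is independent of $(\mathcal S^k)_{k\ge i}$. Harvesting $\mathcal S^i$ lowers $z$ by at least $(H^i-r)_+$. Therefore, using Wald's identity,
$$\sum_{i\le N}(H^i-r)_+\le(H-s)_+,\qquad\mathbb EN\le e_s/e_r\le Cr/s.\tag{8}$$

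Now work on $\mathcal G$. The parent of a harvested node $u$ had a gap larger than $r$, and $z$ only decreases. So $r-\Lambda\le j_u\le r$. By (P), the left side below level $-s$ is a concatenation of pieces, one for each harvested $u$ with $H(\mathcal S_u)>j_u$. That piece is the left side of $\mathcal S_u$ without its first $j_u$ edges.

Cross each piece inside its own slice. Use (6) for its first $r-j_u$ edges, for the junction with the next piece, and for the truncation in the definition of $X_r$. This gives
$$X_s\le\sum_{i\le N}\big(X_r^i+C\Lambda\mathbf 1_{H^i>r/2}\big)\quad\text{on }\mathcal G.\tag{9}$$

*Convergence of the means.* Take expectations in (9) and use (8). We get $\mathsf c_s\le\mathsf c_r+C\log^2r/r$ for $r<s\le r^2$. Iterating along $r,r^2,r^4,\dots$ extends this to all $s>r$, with a larger $C$. Hence $\mathsf c_r$ converges to a limit $\mathsf c$.

*Concentration.* Take $r=\lceil\sqrt s\rceil$ and put $Y_i=X_r^i-\mathsf c_r(H^i-r)_+$. These variables are centred, and $\mathbb E|Y_i|^{3/2}\le Cr^{-1/2}$. The von Bahr–Esseen inequality for martingales and (8) give
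$$\mathbb E\Big|\sum_{i\le N}Y_i\Big|^{3/2}\le Cr^{1/2}/s.$$
The variable $\Delta=X_s-\mathsf c_r(H-s)_+$ vanishes unless $H>s$. By (8), (9) and Hölder's inequality,
$$\mathbb E\Delta_+\le C(r^{1/2}/s)^{2/3}s^{-2/3}+C\Lambda/(rs)+O(r^{-13})=o(1/s).$$
Also $\mathbb E\Delta=(\mathsf c_s-\mathsf c_r)e_s=o(1/s)$. Therefore
$$\mathbb E|X_s-\mathsf c(H-s)_+|=o(1/s).$$
On $\mathcal G$ we have $|\tau_0-X_s|\le Cs$ by (6). Markov's inequality now gives $\mathbb Q(|\tau_0-\mathsf cH|>C's)=o(s^{-2})$. ∎

We next pass to a fixed size. In a map with $n$ vertices, call a pair of vertices $(x,y)$ *$\varepsilon$-good* if the map contains an R-slice $\mathcal S'$, embedded except possibly along its boundary, such that:

- its apex is $y$, and its two sides are geodesics of the map;
- its base is within distance $\varepsilon n^{1/4}$ of $x$;
- it contains all but at most $\varepsilon n$ vertices;
- $|\tau_0(\mathcal S')-\mathsf c\,d(x,y)|\le\varepsilon n^{1/4}$.

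**Proposition 7.** *For some sequence $\varepsilon_n\to0$, whp under $\mathbb P_n$, all but $\varepsilon_nn^2$ pairs are $\varepsilon_n$-good.*

*Proof.* Every $x\neq y$ is the origin of an edge pointing towards $y$, and $E=O(n)$ whp. By (7), it suffices to show that $(A,O)$ is $o(1)$-good whp under $\mathbb Q_n$.

Let $m=n-1$ and $h=\lfloor\delta\sqrt n\rfloor$. At most one node $u$ of height $h$ has more than $m/2$ leaves in its subtree. Let $\hat{\mathbb P}$ be the law of the spine of length $h$ with its side trees, and let $\Sigma$ be the number of leaves in the side trees. For an event $\mathcal F$ about the tree outside $\mathcal S_u$ and a set $\mathcal B$ of slices, the many-to-one formula gives
$$\mathbb Q_n(u\text{ exists},\ \mathcal F,\ \mathcal S_u\in\mathcal B)=\sum_{k<m/2}\hat{\mathbb P}(\mathcal F,\Sigma=k)\,\frac{\mathbb Q(\mathcal B,L=m-k)}{\mathbb Q(L=m)}.\tag{10}$$
The variable $\Sigma$ is a sum of $h$ i.i.d. terms with tail $\sim cx^{-1/2}$. So it is of order $h^2$, and $\hat{\mathbb P}(\Sigma=k)\le Ch^{-2}$ by Gnedenko's local limit theorem. The levels along the spine are of order $\sqrt h$. By Lemma 5(b), so is the lowest level in the side trees.

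Fix $\varepsilon>0$. Let $\mathcal F$ be the event that $\Sigma\le\varepsilon n$, that $|\ell(u)|\le\varepsilon n^{1/4}$, and that all nodes outside $\mathcal S_u$ have level at least $-\varepsilon n^{1/4}$. For small $\delta$ we have $\hat{\mathbb P}(\mathcal F)\ge1-\varepsilon$. By (10) and Lemma 5(a), $u$ exists and $\mathcal F$ holds with probability at least $1-\varepsilon-o(1)$.

Next take $\mathcal B=\{|\tau_0-\mathsf cH|>\varepsilon n^{1/4}\}$. By Proposition 6, the right side of (10) is then at most $Ch^{-2}n^{3/2}\,o(n^{-1/2})=o(1)$.

By Lemma 5(b), $H>\varepsilon n^{1/4}+2$ with probability close to 1 when $\varepsilon$ is small. On this event and $\mathcal F$, the slice $\mathcal S_u$ has apex $O$. By (P), it shares the left side of the whole slice below level $-\varepsilon n^{1/4}-1$. So its base is within $3\varepsilon n^{1/4}+C$ of $A$. Levels decrease by one at each step along its sides, so these are geodesics of the glued map. Thus $(A,O)$ is $C\varepsilon$-good, with $\mathcal S'=\mathcal S_u$. ∎

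## 5. Proofs of Theorems 3 and 2

### 5.1. Subsequential limits

By passing to subsequences and using Skorokhod's theorem, we may assume that almost surely:

- the maps, with distance $n^{-1/4}d$, converge in the GHP sense to a rescaled Brownian sphere $(\mathbf m,D,\mu)$;
- $\mathcal A_{\log^2n}$ and the conclusion of Proposition 7 hold for all large $n$.

Fix such a realization. By (5), (6) and the Arzelà–Ascoli argument, every subsequence has a further subsequence along which $n^{-1/4}d'$ converges uniformly to a metric $D'$ on $\mathbf m$, with $K^{-1}D\le D'\le KD$. The metric $D'$ is geodesic, because the steps of $d'$ are $O(\log^2n)$. We must show that $D'=\mathsf cD$.

Since $\mu$ has full support, every pair of points is a limit of good pairs. Hence
$$D'\le\mathsf cD,\qquad\text{and in particular }\mathsf c>0.$$
Write $|\eta|'$ for the $D'$-length of a path $\eta$.

**Lemma 8.** *Suppose that $x\ne y$ are joined by a unique $D$-geodesic $\gamma$. If $\eta$ is a path from $x'$ to $y'$ that is disjoint from $\gamma$, then*
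$$|\eta|'\ge\mathsf cD(x,y)-2K\big(D(x,x')+D(y,y')\big).$$

*Proof.* Take good pairs converging to $(x,y)$, with slices $\mathcal S'_n$. By uniqueness, both sides of $\mathcal S_n'$ converge to $\gamma$.

Subdivide $\eta$ finely, approximate the subdivision points by ports, and join consecutive ports by $d'$-geodesics. The resulting path has $d'$-length at most $(|\eta|'+o(1))n^{1/4}$. By (5), it stays at distance at least $cn^{1/4}$ from the boundary of $\mathcal S_n'$.

So the path has a connected neighbourhood that avoids this boundary and contains at least $cn$ vertices. Only $o(n)$ vertices lie outside $\mathcal S_n'$. Hence the path lies inside $\mathcal S_n'$.

From the starting point of the path, follow a $d$-geodesic towards the base until it hits the boundary of $\mathcal S_n'$, and then go up that side. This walk stays in $\mathcal S_n'$ and has length at most $(2D(x,x')+o(1))n^{1/4}$. Join the other end of the path to the apex in the same way. Applying (6) to these two walks gives
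$$\tau_0(\mathcal S_n')\le\big(|\eta|'+2KD(x,x')+2KD(y,y')+o(1)\big)n^{1/4}.$$
The left side is $(\mathsf cD(x,y)+o(1))n^{1/4}$. ∎

Call a $D$-geodesic *rigid* if each compact subarc of its interior is the unique geodesic between its endpoints. Trimming the ends of both paths in Lemma 8 gives the following.

**(H)** If $\gamma$ is a rigid geodesic from $x$ to $y$, and $\eta$ is a path from $x$ to $y$ whose interior avoids $\gamma$, then $|\eta|'\ge\mathsf cD(x,y)$.

### 5.2. Rigidity

Let $(\mathbf e,Z)$ be the Brownian excursion and the label process that code the sphere. Let $\mathbf p:\mathbb R/\mathbb Z\to\mathbf m$ be the projection, and let $t_*$ be the time at which $Z$ is minimal. Normalize $Z$ so that $D(\mathbf p(t),\mathbf p(t_*))=Z_t-Z_{t_*}$. We use the following results [LG1, LP, LG2].

1. $\mathbf p(s)=\mathbf p(t)$ if and only if $\mathbf e$ or $Z$ attains at both $s$ and $t$ its minimum over one of the two arcs between them. No time is identified with other times through both $\mathbf e$ and $Z$.
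2. The points $x=\mathbf p(0)$ and $y=\mathbf p(t_*)$ are distributed as two independent samples from $\mu$.
3. For $s\in[0,t_*)$, the path $\gamma_s(r)=\mathbf p(\min\{t\ge s:Z_t=Z_s-r\})$ is a geodesic to $y$. Each of its interior points has a unique geodesic to $y$. In particular $\gamma_s$ is rigid.

Let $\gamma=\gamma_0$. We first show that $|\gamma|'=\mathsf cD(x,y)$.

Fix $0<h<D(x,y)$, and let $t_h$ be the first time at which $Z=-h$. This time is identified with another one through $Z$. By fact 1, it is not a one-sided local minimum of $\mathbf e$. So there are times $0<s<t_h<t<t_*$ with $\mathbf e_s=\mathbf e_t=\min_{[s,t]}\mathbf e$.

Put $r_0=Z_s-\min_{[s,t]}Z>0$. By fact 1, the geodesics $\gamma_s$ and $\gamma_t$ agree at $r=0$ and at $r=r_0$. They differ for $0<r<r_0$. Indeed, $Z$ then takes smaller values on both arcs between the two hitting times, and these times are not identified through $\mathbf e$.

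Apply (H) to the rigid geodesic $\gamma_t[0,r_0]$ and the path $\gamma_s[0,r_0]$. It gives $|\gamma_s[0,r_0]|'\ge\mathsf cr_0$. Since $D'\le\mathsf cD$, every subarc of $\gamma_s[0,r_0]$ has $D'$-length exactly $\mathsf c$ times its $D$-length.

For small $\varepsilon$, the arc $\gamma[h-\varepsilon,h]$ is such a subarc, because $t_{h-\varepsilon}>s$. So the continuous function $h\mapsto\mathsf ch-|\gamma[0,h]|'$ has left derivative zero everywhere. It is therefore constant, and $|\gamma|'=\mathsf cD(x,y)$.

Now let $\eta$ be a $D'$-geodesic from $x$ to $y$, parametrized by $D'$-length. By (H), each excursion of $\eta$ away from $\gamma$ is at least as long, for $D'$, as the arc of $\gamma$ with the same endpoints. Replace each excursion by that arc, run at constant speed over the same time interval. The new path is 1-Lipschitz for $D'$, stays in $\gamma$, and joins $x$ to $y$. Hence
$$D'(x,y)\ge|\gamma|'=\mathsf cD(x,y).$$
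The geometric properties used here do not involve $D'$, and by fact 2 they hold for $\mu^{\otimes2}$-almost every pair. By continuity, $D'=\mathsf cD$. This proves the first assertion of Theorem 3.

### 5.3. The masses

By Lemma 4, all degrees are $O(\log n)$ whp. By Lemma 5(c), (3) and Markov's inequality, we may therefore truncate the masses and assume that they are bounded. By (7), we may work under $\mathbb Q_n$.

Let $\bar{\mathsf m}=\sum\nu_k\mathbb E_k[\mathsf m]$. Let $Y_u$ be the mass of the block of $u$, minus $\bar{\mathsf m}$ if $u$ is a leaf. Before conditioning, these variables are i.i.d. and centred, with exponential tails. Cut the depth-first sequence into runs of $N$ nodes. Given $\varepsilon>0$, Cramér's theorem shows that for large $N$
$$\sum_{\text{runs}}\Big|\sum_{u\in\text{run}}Y_u\Big|\le\varepsilon n,$$
outside an event of exponentially small probability. This survives the conditioning.

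Whp all blocks have size at most $\log^2n$. The contour of the tree then gives a walk of length $O(n\log^2n)$ through the bases of the nodes, in depth-first order. So all but $O(n^{0.9})$ runs have diameter at most $n^{1/5}$ in the map. Leaves correspond bijectively to the vertices other than $O$. The Prokhorov estimate follows, and Theorem 3 is proved. ∎

### 5.4. Proof of Theorem 2

As in [BC], contract each tree of the forest, and then take the dual map. This map has $n$ vertices. Each of its faces of degree $k$ carries one of the $t_k$ leaf-rooted $p$-valent trees with $k$ leaves. We have $t_k\sim C\varrho^{-k}k^{-3/2}$ for $k\equiv2\pmod{p-2}$, and $t_k=0$ otherwise.

Put $g_k=ut_kz^{k/2-1}$. By Euler's formula, the choice of $z$ does not affect $\mathbb P_n$. These weights are admissible for small $z$, and admissibility forces $2\le\Gamma\le\varrho/\sqrt z$. By monotone convergence, there is a largest admissible $z$. Take that value.

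If $\Gamma=\varrho/\sqrt z$, then $J_{11}=\sum(k-1)g_kp_{k-2,0}$ is infinite. Indeed $p_{k,0}\asymp\Gamma^kk^{-1/2}$ for even $k$, so the terms are of order $1/k$ along an arithmetic progression. This contradicts (B1), so $g$ is regular. It is also critical, since otherwise the implicit function theorem would solve (2) for a larger $z$.

Use sides as ports, and decorate each face with a uniform tree. Let $\delta_f$ be the tree distance between leaves, where the edges at the leaves have length $1/2$. Put $w_f=k$ and $\mathsf m_f=(k-2)/(p-2)$, the number of inner vertices of the tree. Then $d'$ is the distance in the forested map between midpoints of edges outside the forest. Whp every vertex is within $O(\log n)$ of such a midpoint.

After forgetting the root, the law of the forested map is $\mathbb P_n$ biased by $1/E$. This bias is negligible in total variation, because $E\ge n-1$ and $E/n$ converges in probability to a constant. Theorem 3 and (B4) give the convergence.

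For uniform $p$-valent maps, take critical weights supported on $k=p$, with $\delta_f=1$ between distinct sides and $\mathsf m_f=1$. ∎

## 6. Counting FK maps

### 6.1. Clusters as Boltzmann maps

We use the nested loop decomposition of [BBG2]. Draw the vertex–face incidence quadrangulation of the map. In each quadrangle, add the diagonal that belongs to $\omega$ or to $\omega^*$. This gives a triangulation with $2n$ triangles.

The triangles form *rings*, each of which separates a primal cluster from a dual cluster. Clusters and rings are the vertices and edges of a tree. The *filling* of a face of a cluster is everything inside that face, including its ring.

Give a weight $t$ to each edge of the map, and put $\alpha=\sqrt{vt}$ and $\beta=\sqrt t$. Use the index 1 for primal clusters and 2 for dual clusters. The fillings of a face of degree $k$ have total weight
$$g_k^{(1)}=b\sum_{l\ge0}\binom{k+l-1}l\alpha^k\beta^lW_l^{(2)},\qquad g_k^{(2)}=a\sum_{l\ge0}\binom{k+l-1}l\beta^k\alpha^lW_l^{(1)},\tag{11}$$
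where $W^{(i)}$ is associated with the weights $g^{(i)}$. Moreover
$$\sum_{n\ge1}Z_nt^n=a\big(W_2^{(1)}-1\big)+b\big(W_2^{(2)}-1\big).\tag{12}$$
All these quantities, as well as $R_i$ and $S_i$, are series in $\sqrt t$ with nonnegative coefficients.

Let $t_c\in(0,\infty)$ be the radius of convergence of (12). For $t<t_c$, both sequences are admissible. Since $\sum_kg_k^{(1)}W_k^{(1)}<\infty$ and $(W_l^{(i)})^{1/l}\to\Gamma_i$, formula (11) implies
$$\alpha\Gamma_1+\beta\Gamma_2\le1.$$
By monotone convergence, admissibility and this inequality also hold at $t=t_c$. We take $t=t_c$ until Section 6.4.

Map the first cut by $x\mapsto\alpha x$ and the second by $x\mapsto1-\beta x$. We get intervals $I_i=[A_i,B_i]$ with $B_1\le A_2$. Let $\rho_i$ be the transported densities and $G_i$ their Stieltjes transforms. By (B2) and (11),
$$G_1^++G_1^--bG_2=X/\alpha^2\ \text{ on }I_1,\qquad G_2^++G_2^--aG_1=(X-1)/\beta^2\ \text{ on }I_2.\tag{13}$$

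### 6.2. The cuts can touch only at the critical point

**Proposition 9.** *If $B_1=A_2$, then $v=v_c(a,b)$.*

*Proof.* Let $X_0=B_1=A_2$. Choose $L>0$ and $\zeta_0\in(-1,1)$ so that $\zeta=\zeta_0+L/(X-X_0)$ sends $A_1$ to $-1$ and $B_2$ to $1$. Put
$$F_1(\zeta)=\frac{\sqrt a\,G_1(X)}{X-X_0},\qquad F_2(\zeta)=\frac{\sqrt b\,G_2(X)}{X-X_0}.$$
These functions are $O(1+|\zeta|)$. They are holomorphic off $(-\infty,-1]$ and off $[1,\infty)$ respectively. Since $G_i\sim1/X$ at infinity, each has a double zero at $\zeta_0$, and
$$F_1''(\zeta_0)/F_2''(\zeta_0)=\sqrt{a/b}.\tag{14}$$
By (13), on the cut of $F_i$ we have
$$F_i^++F_i^--\sqrt q\,F_{3-i}=P_i,\tag{15}$$
where $P_i$ is affine in $\zeta$, with $P_1(\zeta_0)=\sqrt a/\alpha^2$ and $P_2(\zeta_0)=\sqrt b/\beta^2$.

Put $u_1(\phi)=F_1(\cos\phi)$ and $u_2(\phi)=F_2(-\cos\phi)$ for $|\mathrm{Re}\,\phi|\le\pi$. For imaginary $\phi$, equation (15) says that
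$$u_i(\phi+\pi)+u_i(\phi-\pi)-\sqrt q\,u_{3-i}(\phi)$$
is an affine function of $\cos\phi$. By Morera's theorem, this relation extends $u_1$ and $u_2$ to even entire functions. They are $O(e^{|\mathrm{Im}\,\phi|})$ on every vertical strip.

The functions $y_\pm=(\partial^3+\partial)(u_1\pm u_2)$ satisfy
$$y_\pm(\phi+\pi)+y_\pm(\phi-\pi)=2\cos(\pi\vartheta)\,y_\pm(\phi),$$
with $\vartheta=\theta$ for $y_+$ and $\vartheta=1-\theta$ for $y_-$. Every entire solution has the form $e^{i\vartheta\phi}h_1+e^{-i\vartheta\phi}h_2$, with $h_1,h_2$ entire and $\pi$-periodic. When $\theta=0$, the form is $e^{i\vartheta\phi}(h_1+\phi h_2)$ instead. The growth bound makes $h_1$ and $h_2$ trigonometric polynomials.

Put $\chi(\phi)=\int_0^\phi\mathrm s$. Integrating, and using evenness and the growth bound again, we find
$$u_1+u_2\in\mathrm{span}\{1,\cos\phi,\chi(\phi)\},\qquad u_1-u_2\in\mathrm{span}\{1,\cos\phi,\cos((1-\theta)\phi)\}.$$

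Positivity of $\rho_1$ and $\rho_2$ gives $\mathrm{Im}\,u_i(\pi+iy)\ge0$ for $y>0$ and $i=1,2$. So $|\mathrm{Im}(u_1-u_2)|\le\mathrm{Im}(u_1+u_2)$ on this half-line. If $\theta>0$, the right side is $O(e^{\theta y})$. A term $\cos((1-\theta)\phi)$ would make the left side of order $e^{(1-\theta)y}$. Since $\theta<1/2$, this term is absent. Thus in all cases $u_1-u_2$ is affine in $\cos\phi$.

Define $f$ by $f(\cos\phi)=\chi(\phi)$. We have shown that, for one constant $C_1\ne0$, the functions $F_1/C_1$ and $F_2/C_1$ are $f(\zeta)$ and $f(-\zeta)$ minus their tangent lines at $\zeta_0$. Differentiation gives
$$f''(\cos\phi)=\frac{1-\theta^2}{\sin^3\phi}\int_0^\phi\mathrm s(\psi)\sin\psi\,d\psi.$$
So (14) says that $\zeta_0=\cos\phi_0$.

Finally, we have the identity $\chi(\phi+\pi)+\chi(\phi-\pi)-\sqrt q\,\chi(\phi)=2\chi(\pi)$. Use it to compute the affine function in (15), and evaluate at $\zeta_0$:
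$$\sqrt a/\alpha^2=C_1\big(2\chi(\pi)-2\chi(\phi_0)+\sqrt q\,\chi(\pi-\phi_0)\big)=2C_1\,\mathrm s(\pi)\,\mathrm s(\pi-\phi_0).$$
In the same way, $\sqrt b/\beta^2=2C_1\,\mathrm s(\pi)\,\mathrm s(\phi_0)$. Hence $v=\alpha^2/\beta^2=v_c$. ∎

From now on $v\ne v_c$, so that $\alpha\Gamma_1+\beta\Gamma_2<1$. By (11), both sequences are regular. The first condition of (3) holds if $w_f$ is the length $k+l$ of the ring of $f$.

### 6.3. Two consequences of the bound on q

**Lemma 10.** *The sequences $g^{(1)}$ and $g^{(2)}$ are not both critical.*

*Proof.* Let $Q_i(X)=|(X-A_i)(X-B_i)|$. By (B2) and (11),
$$\rho_1(X)=\frac{\sqrt{Q_1(X)}}{2\pi}\Big(\frac1{\alpha^2}-b\int\frac{\rho_2(Y)\,dY}{(Y-X)\sqrt{Q_1(Y)}}\Big).$$
If $g^{(1)}$ is critical, the bracket vanishes at $B_1$. Subtract its value at $B_1$, and put $\tilde\rho_i=\rho_i/(Q_1Q_2)$, which is integrable. We obtain
$$\tilde\rho_1(X)=\frac b2\int\frac{\sqrt{Q_1(Y)}}{\pi\sqrt{Q_1(X)}\,(Y-X)}\cdot\frac{B_1-X}{A_2-X}\cdot\frac{Y-A_2}{Y-B_1}\cdot\frac{B_2-Y}{B_2-X}\;\tilde\rho_2(Y)\,dY.$$
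The first factor has integral 1 over $X\in I_1$. The next three lie in $[0,1)$. Hence $\int\tilde\rho_1<\frac b2\int\tilde\rho_2$.

If $g^{(2)}$ is also critical, then by symmetry $\int\tilde\rho_2<\frac a2\int\tilde\rho_1$. This forces $ab>4$. ∎

Choose $r_i>\Gamma_i$ with $\alpha r_1+\beta r_2<1$. Use the norms $\sum_{i}\sum_{l\ge1}|W_l^{(i)}|r_i^{-l}$ and $\sum_{i}\sum_{k\ge1}|g_k^{(i)}|r_i^k$.

Formula (11) expresses $g$ as an analytic function of $(t,W)$. It is affine in $W$, with bounded linear part $\mathcal B$. Formula (B3) defines an operator $\mathcal C=\partial W/\partial g$, whose entries are at most $l\,\Gamma_i^{k+l}$. It is therefore compact, and analytic in the variables $R_i,S_i$. Put $\mathcal L=\mathcal C\mathcal B$.

**Lemma 11.** *The spectral radius $\lambda$ of $\mathcal L$ is less than 1.*

*Proof.* We use positivity of logarithmic energy, as is customary for matrix models. We may assume $\lambda>0$. By the Krein–Rutman theorem, $\lambda$ has a real eigenvector.

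Recall that $-\log|2\cos\phi-2\cos\psi|=\sum_{j\ge1}\frac2j\cos j\phi\cos j\psi$. By (B3), each component of $\mathcal Ch$ is therefore the moment sequence of the signed measure $\sigma$ on the cut, of total mass zero, such that
$$-2\int\log|x-x'|\,\sigma(dx')=\sum_kh_kx^k/k+\text{const}\quad\text{on the cut}.$$
So the eigenvector corresponds to measures $\sigma_i$ of mass zero on $I_i$. By (11), their logarithmic potentials $\Pi_i$ satisfy
$$2\lambda\Pi_1=b\,\Pi_2+\text{const}\ \text{ on }I_1,\qquad2\lambda\Pi_2=a\,\Pi_1+\text{const}\ \text{ on }I_2.$$
Put $\mathcal E_{ij}=\int\Pi_i\,d\sigma_j$. Then $2\lambda\mathcal E_{11}=b\,\mathcal E_{12}$ and $2\lambda\mathcal E_{22}=a\,\mathcal E_{12}$.

Logarithmic energy is positive definite on measures of mass zero. So both $\sigma_i$ are nonzero. They have disjoint supports, so $\mathcal E_{12}^2<\mathcal E_{11}\mathcal E_{22}$. Hence $4\lambda^2<q\le4$. ∎

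### 6.4. Singularities

The *size* $\xi$ of a filling is half its number of triangles. Let $\mathbb P_k^{\rm fill}$ be the law of a filling of a face of degree $k$, with the weights at $t_c$.

**Proposition 12.** *Exactly one of $g^{(1)},g^{(2)}$ is critical at $t_c$. Which one it is does not change within either of the parameter regions $\{v>v_c\}$ and $\{v<v_c\}$. Theorem 1(1) holds. For either type, every $k$ and every $\varepsilon>0$, and for $j\in k/2+\mathbb N$,*
$$\mathbb P_k^{\rm fill}(\xi=j)\sim b_kj^{-5/2}\ \text{ with }b_k>0,\qquad\mathbb P_k^{\rm fill}(\xi=j)\le C_\varepsilon e^{\varepsilon k}j^{-5/2}.\tag{16}$$

*Proof.* Write a dot for $t\,d/dt$. Let $\Phi(R,S;g)$ be the right side of (2) without the constant 1. For $0<|t|<t_c$ we have
$$(1-\mathcal L)\dot W=\mathcal C\,t\partial_tg,\qquad\dot g=t\partial_tg+\mathcal B\dot W,\qquad(1-J_i)\binom{\dot R_i}{\dot S_i}=\Phi(R_i,S_i;\dot g^{(i)}).\tag{17}$$
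Wherever $1-\mathcal L$ and the $1-J_i$ are invertible, this is an analytic differential equation in a Banach space for the state $(W,R_1,S_1,R_2,S_2)$. The state is continuous up to $|t|=t_c$. On that circle, the entries of $\mathcal L$ are dominated by their values at $t_c$. So $1-\mathcal L$ is invertible there, by Lemma 11.

The diagonal entry of $J_i$ is a series in $t$ with nonnegative coefficients. Through $g_2^{(i)}$, its coefficients of $t$ and $t^2$ are positive. So $|\lambda_\pm(t)|<\lambda_+(t_c)\le1$ when $|t|=t_c$ and $t\ne t_c$. By Cauchy's theorem for (17), the state continues analytically across every such point.

If neither sequence were critical, the state would also continue across $t_c$. This contradicts Pringsheim's theorem. By Lemma 10, exactly one sequence is critical, say $g^{(1)}$.

Change time by $dt/d\sigma=t\det(1-J_1)$. The system becomes analytic at the limiting state. There $t$ and $g$ have zero $\sigma$-derivative. The adjugate of $1-J_1$ has positive entries, so $R_1$ and $S_1$ have positive $\sigma$-derivatives. Hence the trajectory reaches this state at a finite time $\sigma_c$, and $\lambda_+^{(1)}$ crosses 1 transversally there. It follows that $t_c-t\sim c(\sigma_c-\sigma)^2$.

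Thus the state is an analytic function of $\sqrt{t_c-t}$, and $R_1(t_c)-R_1(t)\sim c\sqrt{t_c-t}$. By (17), $\dot W$ and $\dot g$ are also analytic in $\sqrt{t_c-t}$. So $W$ and $g$ have expansions, in norm, of the form
$$y_0+y_1(t_c-t)+y_{3/2}(t_c-t)^{3/2}+O(|t_c-t|^2).$$

Every coordinate of $y_{3/2}$ is positive. To see this, note that all terms of $\dot W=\mathcal C\dot g$ increase with $t$, and that $\mathcal C_{ll}^{(1)}$ contains the monomial $R_1^l$. Therefore
$$\dot W_l^{(1)}(t_c)-\dot W_l^{(1)}(t)\ge c_l\sqrt{t_c-t}.$$
This bound passes in turn to $\dot g^{(2)}$, $\dot W^{(2)}$ and $\dot g^{(1)}$.

The transfer theorem [FS, Ch. VI] and (12) now give the asymptotics of $Z_n$. The proof of that theorem is a Cauchy integral, so it also applies to the Banach-valued series $((t_c/t)^{k/2}g_k(t))_k$, after decreasing $r_i$ slightly. This gives the first part of (16), and the bound
$$g_k^{(1)}(t_c)\,\mathbb P_k^{\rm fill}(\xi=j)\le Cr_1^{-k}j^{-5/2}.$$
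By (11) and (B2), $g_k^{(1)}(t_c)^{-1/k}\to(1-\beta\Gamma_2)/\alpha$. We may choose $r_1$ arbitrarily close to this limit. This proves the second part of (16), and the other type is treated in the same way.

Finally, vary $(a,b,v)$. The state at a fixed $t_0<t_c$ depends analytically on the parameters. So do the $\sigma$-trajectory started from it and its transversal crossing of $\lambda_+^{(1)}=1$. By Pringsheim's theorem, this crossing occurs at the new value of $t_c$. Hence $t_c$ is analytic and the critical type is locally constant. Each of the two regions is connected. ∎

## 7. The geometry of FK maps

Call a cluster *critical* if its type is the critical one. In this section $\mathbb P$ and $\mathbb P_m$ are the Boltzmann laws at $t_c$, with independent fillings. Put $\Xi=\sum_f\xi_f$.

By re-rooting, in the FK map with $n$ edges, the expected number of clusters of a given type that have at least one edge and satisfy a property $\mathcal D$ is
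$$(C+o(1))\,n^{5/2}\;\mathbb E_{\mathbb P}\Big[\frac nE\,;\ \Xi=n,\ \mathcal D\Big].\tag{18}$$
The prefactor does not depend on $\mathcal D$. What follows is a core analysis in the spirit of [BFSS, AW].

Call a critical cluster with $m$ vertices *typical* if its face degrees are at most $C\log n$ and $\sup_k|N_k-\nu_km|\le m^{0.6}$. By (18) and Lemmas 4 and 5, the following hold whp.

**(E1)** All ring lengths, all vertex degrees within clusters, and the sizes of all non-critical clusters are at most $C\log n$.

**(E2)** Critical clusters with $E\le n^{3/4}$ have diameter at most $n^{1/5}$. Those with $E\ge n^{0.95}$ are typical and have $V\ge cE$.

We also have, whp:

**(E3)** The tree of clusters has diameter at most $C\log n$.

Indeed, consider FK maps of any size, weighted at $t_c$, with a marked cluster that has an edge and lies at depth $j\geq 1$ from the root cluster. Their total weight is $a(\mathcal L^jW)_2^{(1)}+b(\mathcal L^jW)_2^{(2)}$. This decays exponentially in $j$ by Lemma 11. Conditioning on $n$ edges costs only a factor $Cn^{5/2}$.

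We take $\varepsilon$ in (16) so small that $e^{\varepsilon k}\le n^{0.005}$ for $k\le C\log n$, and that $\sum\nu_ke^{\varepsilon k}<\infty$.

### Step 1. There is a large cluster

On (E1), some cluster with an edge has all its fillings of size at most $2n/3$. To find it, start at any cluster with an edge, and cross the ring of a larger filling as long as there is one. The filling that points back has size at most $n/3+C\log n$. So this walk in the tree never backtracks, and it must stop.

Consider a fixed cluster with $E<n^{0.95}$ and degrees at most $C\log n$. Put $y=n^{0.97}$. By (16), $\mathbb E\Xi=o(y)$. By Chernoff's bound, the fillings of size at most $y$ sum to less than $n/3$, except with probability $Ce^{-n/(3y)}$.

Outside this event, if $\Xi=n$ and all fillings have size at most $2n/3$, then two fillings exceed $y$. By (16), the probability that $\Xi=n$ and two fillings exceed $y$ is at most
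$$CE^2n^{0.01}y^{-3/2}y^{-5/2}=CE^2n^{-3.87}.$$
Since $\mathbb E_{\mathbb P}[E]<\infty$, these clusters contribute $O(n^{-0.37})$ to (18). So whp there is a cluster with $E\ge n^{0.95}$. By (E1) and (E2), it is critical and typical.

### Step 2. Its size

Fix a typical cluster with $m\ge cn^{0.95}$ vertices, and fill its faces independently. Put $\kappa=\sum_k\nu_k\mathbb E_k^{\rm fill}[\xi]$. By (16),
$$\mathbb E\Xi=\kappa m+o(m^{2/3}),\qquad\sum_f\mathbb P(\xi_f>x)\le Cmx^{-3/2}.$$
Truncation at $x$ then shows that any subsum of $\Xi$ deviates from its mean by more than $x$ with probability at most $Cmx^{-3/2}$.

There are about $\nu_1m$ faces of degree 1, and $\nu_1>0$. By Gnedenko's local limit theorem, a subsum that includes $cm$ of them has atoms of size at most $Cm^{-2/3}$. Split $\Xi$ into two such subsums. If $\Xi=n$, one of them deviates from its mean by at least $|n-\mathbb E\Xi|/2$. Hence
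$$\mathbb P(\Xi=n\mid\text{cluster})\le Cm^{1/3}|n-\kappa m|^{-3/2}\quad\text{if }|n-\kappa m|\ge n^{2/3}.$$

For $A\ge1$, call $\{m:|n-\kappa m|\le An^{2/3}\}$ the *window*. By (18) and Lemma 5(a), the expected number of these clusters with $m$ outside the window is at most
$$C\sum_m(n/m)^{7/2}m^{1/3}|n-\kappa m|^{-3/2}\le Cn^{2-0.95\cdot13/6}+CA^{-1/2}.$$
The first term tends to 0. So with probability at least $1-CA^{-1/2}-o(1)$, there is a typical critical cluster with $m$ in the window.

Inside the window we have a sharper estimate. By (16) and dominated convergence, $\sum_{\deg f\ge2}\mathbb P(\xi_f>xm^{2/3})\to cx^{-3/2}$. By the classical criterion for triangular arrays, the centred sum over these faces, divided by $m^{2/3}$, converges to a fixed $3/2$-stable law. Convolving with Gnedenko's local limit for the faces of degree 1 gives
$$\mathbb P(\Xi=n\mid\text{cluster})=m^{-2/3}\Big(\varphi\Big(\frac{n-\kappa m}{m^{2/3}}\Big)+o(1)\Big).\tag{19}$$
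Here $\varphi$ is a positive stable density, and the estimate is uniform over typical clusters.

### Step 3. The law of the large cluster

Let $\mathbb M_n$ be the measure (18) on FK maps with a marked typical critical cluster whose size lies in the window. For typical clusters, $E/m$ tends to a constant. So by (19), under $\mathbb M_n$ and given $m$, the marked cluster has law $\mathbb P_m$, up to $o(1)$ in total variation. By (B4), it converges to the Brownian sphere for its own graph distance.

To control the fillings, divide the faces of degree 1 into two classes by independent fair coins. Suppose that an event $\mathcal D$ does not depend on the fillings of one of the two classes. Condition on everything except these fillings, and use the bound $Cn^{-2/3}$ on atoms. This gives
$$\mathbb M_n(\mathcal D)\le C_A\max_{m\in\text{window}}\mathbb P_m(\mathcal D)+o(1).\tag{20}$$

Under $\mathbb P_m$, whp no filling is larger than $n^{3/4}$. Applying (20) once for each class, the same holds under $\mathbb M_n$. So the marked cluster is the only cluster with more than $n^{3/4}$ edges. Up to $o(1)$, the measure $\mathbb M_n$ is therefore the restriction of the FK law to an event of probability at least $1-CA^{-1/2}-o(1)$.

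This proves Theorem 1(2), except for the identification of the critical type. For that, take $a=b=1$ and $v<1$. The model is then bond percolation with parameter less than $1/2$ on a uniform map. It is subcritical on the local limit [MN], so there is no giant primal cluster. By Proposition 12, the dual type is critical throughout $\{v<v_c\}$. By duality, the primal type is critical throughout $\{v>v_c\}$.

### Step 4. Distances and mass

We apply Theorem 3 to the giant cluster. Let $w_f$ be the length of the ring of $f$. Let $\mathsf m_f\le2\xi_f+1$ be the number of vertices of the map strictly inside the filling. There are two cases.

- If the cluster is primal, use corners as ports. Let $\delta_f$ be the graph distance in the filled polygon, including its sides.
- If the cluster is dual, use sides as ports, and regard each side as the midpoint of the closed edge that crosses it. Let $\delta_f$ be the distance along the edges of the map inside the filling.

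In both cases $1\le\delta_f\le w_f$ between distinct ports, and (3) holds. The metric $d'$ is exactly the distance between ports in the whole map.

A face of degree 1 has a single port, so $d'$ does not depend on the fillings of such faces. By (20), the metric conclusion of Theorem 3 holds under $\mathbb M_n$. The conclusion about masses also holds: apply (20) separately to the faces of degree at least 2 and to each of the two classes.

It remains to show that the fillings have small diameter. By (E1), (E2), (E3) and Step 3, every vertex of a filling is within distance $Cn^{1/5}\log n$ of its ring in the triangulation. By (E1), each dual vertex meets at most $C\log n$ rings, each of length at most $C\log n$. So every face of the map has degree at most $C\log^2n$. Hence, in the map itself, every vertex of a filling is within distance $Cn^{1/5}\log^3n=o(n^{1/4})$ of the ports of that face.

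Consequently, the map with distances divided by $n^{1/4}$ and its uniform measure is at GHP distance $o(1)$ from the giant cluster with distance $\mathsf c\,n^{-1/4}d$ and its uniform measure. By Step 3, the latter converges to a fixed multiple of the Brownian sphere. Letting $A\to\infty$ completes the proof of Theorem 1. ∎

## References

[AA] L. Addario-Berry, M. Albenque, Convergence of non-bipartite maps via symmetrization of labeled trees, *Ann. H. Lebesgue* 4 (2021).

[AW] L. Addario-Berry, Y. Wen, Joint convergence of random quadrangulations and their cores, *Ann. Inst. H. Poincaré Probab. Stat.* 53 (2017).

[AMS] M. Albenque, L. Ménard, G. Schaeffer, Local convergence of large random triangulations coupled with an Ising model, *Trans. Amer. Math. Soc.* 374 (2021).

[BFSS] C. Banderier, P. Flajolet, G. Schaeffer, M. Soria, Random maps, coalescing saddles, singularity analysis, and Airy phenomena, *Random Structures Algorithms* 19 (2001).

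[BD] N. Berestycki, W. Da Silva, The self-dual point of Fortuin–Kasteleyn planar maps is critical, arXiv:2512.05867.

[BB1] O. Bernardi, M. Bousquet-Mélou, Counting colored planar maps: algebraicity results, *J. Combin. Theory Ser. B* 101 (2011).

[BB2] O. Bernardi, M. Bousquet-Mélou, Counting coloured planar maps: differential equations, *Comm. Math. Phys.* 354 (2017).

[BBG1] G. Borot, J. Bouttier, E. Guitter, More on the O(n) model on random maps via nested loops: loops with bending energy, *J. Phys. A* 45 (2012).

[BBG2] G. Borot, J. Bouttier, E. Guitter, Loop models on random maps via nested loops: case of domain symmetry breaking and application to the Potts model, *J. Phys. A* 45 (2012).

[BC] M. Bousquet-Mélou, J. Courtiel, Spanning forests in regular planar maps, *J. Combin. Theory Ser. A* 135 (2015); arXiv:1306.4536.

[BN] M. Bousquet-Mélou, H. Notarantonio, The 3-state Potts model on planar triangulations: explicit algebraic solution, arXiv:2510.08414.

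[BG] J. Bouttier, E. Guitter, Planar maps and continued fractions, *Comm. Math. Phys.* 309 (2012).

[Bu] T. Budd, The peeling process of infinite Boltzmann planar maps, *Electron. J. Combin.* 23 (2016).

[CL] N. Curien, J.-F. Le Gall, First-passage percolation and local modifications of distances in random triangulations, *Ann. Sci. Éc. Norm. Supér.* 52 (2019).

[Ey] B. Eynard, *Counting Surfaces*, Birkhäuser, 2016.

[FS] P. Flajolet, R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.

[GJSZ] A. Guionnet, V. Jones, D. Shlyakhtenko, P. Zinn-Justin, Loop models, random matrices and planar algebras, *Comm. Math. Phys.* 316 (2012).

[GM] E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for γ ∈ (0,2), *Invent. Math.* 223 (2021).

[Ko] I. Kortchemski, Invariance principles for Galton–Watson trees conditioned on the number of leaves, *Stochastic Process. Appl.* 122 (2012).

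[LG1] J.-F. Le Gall, The topological structure of scaling limits of large planar maps, *Invent. Math.* 169 (2007).

[LG2] J.-F. Le Gall, Geodesics in large planar maps and in the Brownian map, *Acta Math.* 205 (2010).

[LG3] J.-F. Le Gall, Uniqueness and universality of the Brownian map, *Ann. Probab.* 41 (2013).

[LP] J.-F. Le Gall, F. Paulin, Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere, *Geom. Funct. Anal.* 18 (2008).

[Le] T. Lehéricy, First-passage percolation in random planar maps and Tutte's bijection, *Electron. J. Probab.* 27 (2022).

[Ma] C. Marzouk, Scaling limits of random bipartite planar maps with a prescribed degree sequence, *Random Structures Algorithms* 53 (2018).

[MN] L. Ménard, P. Nolin, Percolation on uniform infinite planar maps, *Electron. J. Probab.* 19 (2014).

[Mi1] G. Miermont, An invariance principle for random planar maps, *Fourth Colloquium on Mathematics and Computer Science*, DMTCS Proc. (2006).

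[Mi2] G. Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations, *Acta Math.* 210 (2013).

[St] B. Stufler, Non-bijective scaling limits and phase transitions of planar maps, arXiv:2608.21063.
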